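\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
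\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness theorems for hypergeometric values]{Finiteness theorems for special values of finite field hypergeometric functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many values of finite field hypergeometric functions are known to be given by Jacobi sums or by eigenvalues of modular forms. We fix the order and the argument of the function and allow characters of all orders. We prove that, up to twist, only finitely many non-CM elliptic newforms and Siegel eigenforms of degree $2$ and general type can appear, and that the parameters admitting a closed form make up finitely many linear families. Both results follow from a Manin--Mumford theorem for the Galois groups of multiplicative character sums on an arbitrary smooth affine variety over $\Q$.
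\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Much of the literature on hypergeometric functions over finite fields consists of special evaluations, in which one value is expressed through Jacobi sums or Hecke eigenvalues \cite{AO, AGLT, DM, G, GLRT, McC, MP}. New examples continue to be found, and one would like to know whether the supply is infinite and how it is organized. In this paper we answer both questions for every fixed order and rational argument.

The functions go back to Greene \cite{G} and Katz \cite{K1}, and we follow the normalization of McCarthy \cite{McC}. Multiplicative characters of $\F_q$ are extended by $\chi(0)=0$. We write $\varepsilon$ and $\phi$ for the trivial and quadratic characters, and $g(\chi)$ for the Gauss sum. Then
\begin{multline}\label{def_F}
{}_{n+1}F_n\biggl(\begin{matrix}A_0,&A_1,&\dots,&A_n\\ &B_1,&\dots,&B_n\end{matrix}\Bigm| t\biggr)_q\\
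:=\frac1{q-1}\sum_\chi\prod_{i=0}^n\frac{g(A_i\chi)}{g(A_i)}\prod_{j=1}^n\frac{g(\overline{B_j\chi})}{g(\overline{B_j})}\,g(\overline\chi)\,\chi(-1)^{n+1}\chi(t).
\end{multline}
Two typical evaluations are the following.

\begin{theorem}[Ahlgren, Ono \cite{AO}]\label{thm_AO}
If $\sum d(n)q^n$ is the newform of weight $4$ and level $8$, then ${}_4F_3(\phi,\phi,\phi,\phi;\varepsilon,\varepsilon,\varepsilon\,|\,1)_p=d(p)+p$ for all odd primes $p$.
\end{theorem}

\begin{theorem}[McCarthy, Papanikolas \cite{MP}]\label{thm_MP}
There are newforms $\sum a(n)q^n$ and $\sum b(n)q^n$ of level $32$ and weights $2$ and $3$ such that, for all odd primes $p$,
\[{}_4F_3(\phi,\phi,\phi,\phi;\varepsilon,\varepsilon,\varepsilon\,|\,{-1})_p=a(p)b(p).\]
Under a conjecture of van Geemen and van Straten, this is $(\frac2p)$ times the $T(p)$-eigenvalue of a Siegel eigenform of degree $2$.
\end{theorem}

\noindent Theorem \ref{thm_MP} rests on the finite field version of an identity of Whipple \cite{McC}, which has four free characters. We will see that finitely many families of this kind, together with finitely many isolated points, account for all such degenerations.

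Our results hold for general character sums, so we set up the notation in that generality. Let $X$ be a smooth affine variety over $\Q$ of pure dimension $m$, let $f_1,\dots,f_d$ be units on $X$, and put $\T=(\Q/\Z)^d$. Let $X_N$ be the $\mu_N^d$-cover of $X$ given by $w_i^N=f_i$. An element $x\in\T$ killed by $N$ defines the character $\zeta\mapsto\prod\zeta_i^{Nx_i}$ of $\mu_N^d$. We call $x$ \emph{clean} if $H^*_c(X_N)\to H^*(X_N)$ is an isomorphism on the eigenspaces of this character, and we let $U\subseteq\T$ be the set of clean elements.

Throughout, $\ell$ denotes a prime together with an isomorphism $\C\cong\Qb_\ell$. For $x\in U$ let $V_{x,\ell}$ be the eigenspace in $H^m(X_{N,\Qb},\Qb_\ell)$. It is a Galois representation of $\Q(\mu_N)$ of dimension $r=|\chi(X)|$. At almost all primes $\mathfrak p$ its Frobenius trace is
\[(-1)^m\sum_{u\in X(\F_{\mathfrak p})}\ \prod_{i=1}^d\Bigl(\frac{f_i(u)}{\mathfrak p}\Bigr)_N^{Nx_i}.\]
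Let $\fh_{x,\ell}$ be the Lie algebra of the Zariski closure of the Galois image, and let $\fh_{x,\ell}^{\rm ss}$ be its quotient by the radical. Define
\begin{align*}
\rho(x)&:=\text{the rank of }\fh^{\rm ss}_{x,\ell},\\
\delta(x)&:=\text{the largest dimension of a simple factor of }\fh^{\rm ss}_{x,\ell}\text{, over all }\ell,
\end{align*}
with $\delta(x)=0$ if there is no such factor. By a theorem of Hui \cite[Thm.~3.19, Rem.~3.22]{Hu}, $\rho(x)$ does not depend on $\ell$. At one extreme, $\rho(x)=r-1$ means that the group contains $\mathrm{SL}_r$. At the other, $\rho(x)=0$ means that the sum has a \emph{closed form}: over some number field the trace is a sum of $r$ algebraic Hecke characters.

By an \emph{eigenform} we will mean either a non-CM elliptic newform of weight at least $2$, or a cuspidal Siegel eigenform of degree $2$ and weight at least $3$ that is of general type, in the sense that its Galois representations all have Zariski dense image in $\mathrm{GSp}_4$. Two eigenforms are \emph{twists} if their Galois representations differ by a character. An eigenform \emph{occurs at $x$} if, for every $\ell$, its adjoint representation on $\mathfrak{sl}_2$ or $\mathfrak{sp}_4$ becomes, over some number field, a subquotient of a tensor power of $\End V_{x,\ell}$. This is a weak requirement. It holds whenever a constituent of $V_x$ is the representation of the form twisted by a Hecke character or, as in Theorem \ref{thm_MP}, tensored with another representation.

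Now fix $n\ge1$ and $t\in\Q^*$. A \emph{parameter} is a tuple $(\alpha_0,\dots,\alpha_n;\beta_1,\dots,\beta_n)$ in $\Q/\Z$ with $\alpha_i\ne\beta_j$ for all $0\le i,j\le n$, where $\beta_0=0$. It determines characters $A_i,B_j$ through power residue symbols. When $t=1$ we treat the \emph{balanced} parameters, those with $\sum\alpha_i=\sum\beta_j$, and the unbalanced ones as two separate sets. In each case \eqref{def_F} is, up to Jacobi sums, a clean sum of the above type (Lemma \ref{lem_hyp}). Our main results are as follows.

\begin{theorem}\label{thm_forms}
Fix $n$ and $t$. Up to twist, only finitely many eigenforms occur in the functions ${}_{n+1}F_n(t)$, as the parameter ranges over tuples of all orders.
\end{theorem}

A \emph{coset} is the image in $\T$ of an affine subspace of $\Q^d$, possibly a point. Cosets are thus the linear families of characters.

\begin{theorem}\label{thm_families}
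Fix $n$, $t$ and $k\ge0$. There are finitely many cosets such that a parameter has $\rho\le k$ if and only if it lies on one of them. The same is true for $\delta\le k$. In particular, the closed form evaluations of ${}_{n+1}F_n(t)$ consist of finitely many linear families and finitely many sporadic cases.
\end{theorem}

For example, Theorem \ref{thm_MP} exhibits a parameter with $r=4$, $\rho=1$ and $\delta=3$. It lies on the coset of well-poised parameters, along which Whipple's identity forces $\delta\le3$.

Both theorems are special cases of the next one. We give $\T$ the Zariski topology that it inherits as the torsion subgroup of $(\C^*)^d$. By Laurent's theorem \cite{La}, the closed sets are the finite unions of cosets. Along a coset $C$ that meets $U$, the classical integrals $\int f_1^{y_1}\cdots f_d^{y_d}\,\omega$ satisfy contiguity relations in $y$. We write $\fg_C$ for the semisimple part of the Lie algebra of their difference Galois group (see Section \ref{sec_contig}).

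\begin{theorem}\label{thm_main}
Let $X$ and $f_1,\dots,f_d$ be as above.
\begin{enumerate}
\item For every $k$, the sets $\{x\in U:\rho(x)\le k\}$ and $\{x\in U:\delta(x)\le k\}$ are closed in $U$.
\item If a coset $C$ meets $U$, then $\fg_C$ is a direct factor of $\fh^{\rm ss}_{x,\ell}$ for some $x\in C\cap U$ and some $\ell$.
\item Up to twist, only finitely many eigenforms occur at points of $U$.
\end{enumerate}
\end{theorem}

\noindent Part (2) says that every family in Theorem \ref{thm_families} has a classical counterpart. For instance, if $\rho=0$ along $C$ then $\fg_C=0$, so on a sublattice of finite index the contiguity relations split into recurrences of first order.

The closest earlier results that we know are of three kinds. The equidistribution theorems of Katz \cite{K2} and of Forey, Fres\'an and Kowalski \cite{FFK} describe these sums statistically as the characters vary, but they do not constrain the shape of a sparse set of exceptions. Cadoret and Tamagawa \cite{CT} prove finiteness in the other direction, with the characters fixed and $t$ varying. Finally, gamma evaluations of ${}_2F_1$ with a free parameter are studied through contiguity in \cite{BF, Eb, IwK}. A model for the shape of Theorem \ref{thm_families} is Aoki's description \cite{Ao} of the Hodge classes on Fermat surfaces, which concerns relations among Jacobi sums.

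The proof is $p$-adic. Frobenius transports the Hodge filtrations at $x,px,p^2x,\dots$ to a single vector space, where each of them is split by the Galois group. If the group is small, these filtrations are therefore in special position. On the other hand, by passing to a Galois conjugate of $x$ we can prescribe a block of its digits in base $p$. This moves the filtrations independently by contiguity relations, and so puts them in general position. As $p$ must not divide the order of $x$, no fixed prime will do. We make every estimate polynomial in $p$, and then show that an exceptional coset of large height is never maximal.

Two of the ideas are borrowed. The analytic dependence of Frobenius on the exponents is the Boyarsky principle \cite{Bo, Dw, Lo}. The comparison of Hodge filtrations with Frobenius, using purity as a substitute for semisimplicity, is modelled on work of Lawrence and Venkatesh \cite{LV}.

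The paper is organized as follows. Section \ref{sec_sums} relates \eqref{def_F} to clean sums. Section \ref{sec_contig} realizes the difference Galois group in $\ell$-adic cohomology, and Section \ref{sec_hodge} studies Hodge filtrations and Frobenius in families. Section \ref{sec_lemmas} contains three elementary lemmas. The theorems are proved in Section \ref{sec_proofs}, and Section \ref{sec_remarks} has some closing remarks.

\section{Clean Character Sums}\label{sec_sums}

Cleanness makes sense for the local system of $f^y=\prod f_i^{y_i}$ for any $y\in\C^d$. With coefficients in the universal such local system, $R\Gamma_c\to R\Gamma$ is a map of perfect complexes over $\Z[\Z^d]$, compatible with specialization. Hence the clean characters form a Zariski open subset of $\Gm^d$ defined over $\Q$. In particular $U$ is open and stable under $\widehat\Z^*$.

Since $X$ is affine, the cohomology at a clean character is concentrated in degree $m$. By Deligne's weight bounds and Poincar\'e duality, $V_{x,\ell}$ is pure of weight $m$ and $V_{-x,\ell}\cong V_{x,\ell}^\vee(-m)$. The representations $V_{\sigma x,\ell}$, for $\sigma\in\widehat\Z^*$, are the conjugates of $V_{x,\ell}$ under $\mathrm{Gal}(\Qb/\Q)$. We assume $r\ge1$, as otherwise there is nothing to prove.

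Let
\[X_t=\{(u_0,\dots,u_n): tu_0\cdots u_n=1,\ u_i\neq1\},\]
with the local system of $\prod u_i^{\alpha_i}(1-u_i)^{\beta_i-\alpha_i}$. For balanced parameters at $t=1$ we use a slightly larger variety $X_1'$. It is the blow-up of the torus $\prod u_i=1$ at $(1,\dots,1)$, minus the strict transforms of the divisors $u_i=1$. It is smooth and affine, and the local system extends to it as $\prod u_i^{\alpha_i}v_i^{\beta_i-\alpha_i}$, where $v_i=(1-u_i)/(1-u_0)$ is a unit.

\begin{lemma}\label{lem_hyp}
Every parameter is clean for $X_t$, or for $X_1'$ in the balanced case. The character sum over $X_t$ equals
\[-\prod_{i=0}^nJ(A_i,\overline{A_i}B_i)\cdot{}_{n+1}F_n(t)_q,\qquad B_0=\varepsilon,\]
and the sum over $X_1'$ differs from the sum over $X_1$ by a Jacobi sum.
\end{lemma}

\begin{proof}
By orthogonality the sum over $X_t$ is $\frac1{q-1}\sum_\chi\chi(t)\prod_iJ(A_i\chi,\overline{A_i}B_i)$. The formula follows from $J(A,B)=AB(-1)g(A)g(B)g(\overline{AB})/q$, which holds for $B\ne\varepsilon$. The extra points of $X_1'$ are those with $1+v_1+\dots+v_n=0$ on the exceptional divisor, and they contribute a Jacobi sum.

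Take the closure of the torus in $(\mathbb P^1)^{n+1}$, blown up at $(1,\dots,1)$ if $t=1$. It suffices to show that the local system is acyclic on small neighbourhoods of each boundary point. At a point with $u_i=0$ and $u_j=\infty$, these neighbourhoods carry the circle action $(u_i,u_j)\mapsto(\zeta u_i,\zeta^{-1}u_j)$. The monodromy along its orbits has exponent $\alpha_i-\beta_j\neq0$, which gives acyclicity. At every other point the boundary has normal crossings, and some branch has exponent $\beta_i-\alpha_i\ne0$ or $\sum\beta_j-\sum\alpha_i\ne0$.
\end{proof}

For a coset $C$ we choose an affine subspace $\A_C$ of $\Q^d$ with image $C$, and let $\Lambda_C\subseteq\Z^d$ be the lattice of translations preserving it. A base point $y_0$ and a basis $L$ of $\Lambda_C$ give coordinates $y=y_0+Lz$, which identify $C$ with $(\Q/\Z)^e$.

The \emph{height} of $C$ is the least $T\ge2$ such that $C$ is an irreducible component of a subgroup defined by equations $\langle v,x\rangle=0$ with $v\in\Z^d$ and $|v|\le T$. There are finitely many cosets of bounded height. By Cramer's rule and lattice reduction, $C$ has a point of order $T^{O(1)}$, and $L$ can be chosen with entries of size $T^{O(1)}$. We call $x\in C$ \emph{$R$-generic in $C$} if every $v\in\Z^d$ with $|v|\le R$ and $\langle v,x\rangle=0$ vanishes on all of $C$.

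\section{Contiguity Relations and Their Galois Groups}\label{sec_contig}

Put $\nabla_y=d+\sum y_i\,df_i/f_i$ and $H(y)=\Omega^m(X)/\nabla_y\Omega^{m-1}(X)$. If $y\in\Q^d$ lies over $x$, then $\omega\mapsto f^y\omega$ identifies $H(y)$ with the $x$-eigenspace of $H^m_{\rm dR}(X_N)$. Choose a smooth projective compactification $\overline X$ with simple normal crossings boundary $E=\sum E_j$, and put $\lambda_j(y)=\sum_iy_i\ord_{E_j}f_i$. For an integer vector $b=(b_j)$ let
\[\cK_b(y)=\bigl(\Omega^\bullet_{\overline X}(\log E)(\textstyle\sum b_jE_j),\nabla_y\bigr).\]
We use the following standard facts \cite{EV}. The first two hold with $y$ in any base ring.
\begin{itemize}
\item Multiplication by $f^u$, for $u\in\Z^d$, gives isomorphisms $\cK_b(y+u)\cong\cK_{b-\lambda(u)}(y)$ and $H(y+u)\cong H(y)$. We call these \emph{shifts}. They are the contiguity relations.
\item Raising $b_j$ by one is a quasi-isomorphism once $\lambda_j(y)-b_j-1$ is inverted.
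\item For fixed $y\in\C^d$, the complex $\cK_b(y)$ computes the cohomology of $X$ when all $b_j\gg0$, and the cohomology with compact support when all $b_j\ll0$.
\end{itemize}

Let $C$ be a coset meeting $U$. Let $\cD_C$ be $H(y)$ at the generic point of $\A_C$. It is a difference module over $\Q(z)$ for the shifts by $\Lambda_C$. Let $H_b=\mathbb H^m(\overline X,\cK_b)$, a finitely generated $\Q[z]$-module. Over the local ring at a rational point $y$ lying over $U$, the module $H_b$ is independent of $b\gg0$ and is free with fibre $H(y)$. By cleanness and Nakayama's lemma, every $H_b$ surjects onto it. So the image of $H_0$ in $\cD_C$ is a vector bundle near all such points $y$.

A subobject or a morphism of tensor constructions on $\cD_C$ is regular and of constant rank on a dense open set. Since $y+\Lambda_C$ is Zariski dense, shift invariance gives the same at $y$. Thus evaluation at $y$ is a fibre functor. Let $G_C(y)\subseteq\GL(H(y))$ be the product of the scalars and the resulting difference Galois group, and let $\fg_C(y)$ be the derived algebra of $\Lie G_C(y)$.

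Restricting the shifts to a sublattice of finite index does not change the identity component of the Galois group. A suitable restriction, together with a finite extension of the constants, makes the group connected. Indeed, a finite cover of $\A_C$ to which the shifts lift has a translation invariant branch locus, so it is geometrically trivial.

We next describe $G_C(y)$ geometrically. For $a\ge1$ let $Y=X^{2a}$, with the units
\[\tilde f_i=\frac{f_i(u_1)\cdots f_i(u_a)}{f_i(u_{a+1})\cdots f_i(u_{2a})}.\]
Duality and the K\"unneth formula identify $H^{2am}(Y,\nabla_y)$ with $(\End H(y))^{\otimes a}$, compatibly with shifts. Let $\pi\colon Y\to\Gm^e$ be given by the monomials $\tilde f^u$, for $u$ in the basis $L$, and let $Z=\pi^{-1}(1)$. Define
\[I_a(y)=\ker\bigl(H^{2am}(Y,\nabla_y)\to H^{2am}(Y\setminus Z,\nabla_y)\bigr).\]

\begin{prop}\label{prop_inv}
The group $G_C(y)$ is reductive, and $I_a(y)$ is its space of invariants in $(\End H(y))^{\otimes a}$. Hence $G_C(y)$ is the pointwise stabilizer of the spaces $I_a(y)$.
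\end{prop}

\begin{proof}
Let $W=(\End\cD_C)^{\otimes a}$. The series $\pi^{-z}=\exp(-\sum z_k\log\pi_k)$ acts on local cohomology along $Z$, polynomially in $z$, and it carries $\nabla_{y_0}$ to $\nabla_y$. So each class in $H_Z^{2am}(Y,\nabla_{y_0})$ gives a shift invariant element of $W$, and the values of these elements at $y$ fill out $I_a(y)$. We show that $W$ is semisimple and has no other invariant elements. We may extend the constants to $\C$.

The Mellin transform \cite{LS} of a holonomic module on $\Gm^e$ is the localization of its global sections at the nonzero polynomials in the Euler operators. It is exact, and it takes simple modules to simple difference modules or to zero. A simple module with nonzero transform is the only simple submodule of that transform. So the only simple module whose transform is the trivial object of rank one is the delta module $i_+\C$ at the identity.

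Now $W$ is the transform of $H^0\pi_+\mathcal L$, where $\mathcal L=(\mathcal O_Y,\nabla_{y_0})$ has finite monodromy. Extend $\pi$ to a projective morphism, and let $\mathcal N$ be the direct image of the intermediate extension of $\mathcal L$. By the decomposition theorem \cite{BBD}, $\mathcal N$ is a direct sum of simple modules placed in various degrees. The map $\mathcal N\to\pi_+\mathcal L$ is surjective on Mellin transforms in degree $0$. Indeed, these transforms are computed by twisted de Rham cohomology at a very general $z\in\C^e$. Such a $z$ is clean, and the isomorphism $H_c^{2am}(Y)\to H^{2am}(Y)$ factors through the cohomology of $\mathcal N$.

So $W$ is semisimple, and each invariant element comes from a morphism $i_+\C\to\mathcal N\to\pi_+\mathcal L$, that is, from $H^{2am}_Z(Y,\nabla_{y_0})$. The last assertion holds because a reductive group is determined by its invariant tensors \cite[Prop.~3.1]{De}.
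\end{proof}

The same kernel in \'etale cohomology defines a Galois stable subspace $I_a(x)$ of $(\End V_{x,\ell})^{\otimes a}$, for $x\in C\cap U$. Let $G_C(x)$ be the pointwise stabilizer of these subspaces and $\fg_C(x)$ its derived Lie algebra. Let $\fc(x)=I_1(x)$ and $\fc(y)=I_1(y)$; these are the commutants of $G_C(x)$ and $G_C(y)$. Comparison with Betti cohomology identifies $G_C(x)$ with $G_C(y)$ over $\C$.

If $C\subseteq C'$, then the set $Z$ for $C$ contains that for $C'$, and so $G_C(x)\subseteq G_{C'}(x)$. By constancy of ranks, whether $\fg_C(x)$ is an ideal of $\fg_{C'}(x)$ does not depend on $x\in C\cap U$.

\begin{prop}\label{prop_struct}
Let $x,x'\in C\cap U$ be killed by $N$.
\begin{enumerate}
\item $\fc(x)\cong\fc(x')$ as Galois representations of $\Q(\mu_N)$.
\item The kernel $\fn$ of the action of $\fh_{x,\ell}$ on $\fc(x)$ satisfies $[\fn,\fn]\subseteq\fh_{x,\ell}\cap\fg_C(x)\subseteq\fn$.
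\item Let $\fk_\ell(C)$ be the semisimple part of the Galois Lie algebra of $\fc(x)$, which is independent of $x$. Then
\[\fh_{x,\ell}^{\rm ss}\cong(\fh_{x,\ell}\cap\fg_C(x))^{\rm ss}\oplus\fk_\ell(C).\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) The cover of $Y$ given by the $N$th roots of the $\pi_k$ has a canonical section over $Z$. So the local systems for $x$ and $x'$ are isomorphic on an \'etale neighbourhood of $Z$, and excision identifies the two groups $H_Z^{2m}(Y)$ in every cohomology theory. In de Rham cohomology this identification is multiplication by a power of $\pi$, as in the previous proof. An invariant element of $W$ that vanishes at one point over $U$ is zero. Hence the kernels of the two maps to $H^{2m}(Y)$ correspond in de Rham cohomology, and therefore in \'etale cohomology.

(2) The Galois group normalizes the reductive group $G_C(x)$, so $\fh_{x,\ell}\subseteq\Lie G_C(x)+\fc(x)$. The elements of the right side that centralize $\fc(x)$ form the direct sum of $\fg_C(x)$ and an abelian algebra.

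(3) This follows from (1) and (2).
\end{proof}

\section{Hodge Filtrations and the Boyarsky Principle}\label{sec_hodge}

In this section we fix a coset $C_0$ of positive dimension meeting $U$, and write $\A=\A_{C_0}$ and $\Lambda=\Lambda_{C_0}$. Implied constants depend only on $X$, the $f_i$ and $C_0$.

Choose a finite set $\mathcal V$ of integral linear forms, nonconstant on $\A$ and including the nonconstant $\lambda_j$, such that
\[U_0:=\{x\in C_0:\langle v,x\rangle\ne0\text{ for all }v\in\mathcal V\}\subseteq U.\]
The \emph{wall forms} are the functions $\langle v,y\rangle-k$ with $v\in\mathcal V$ and $k\in\Z$. Their zero sets, the \emph{walls}, cut $\A(\mathbb R)$ into open \emph{chambers}. We enlarge $\mathcal V$ so that the chambers are bounded. There are finitely many of them modulo $\Lambda$.

On a chamber $\Delta$ the vector $b(\Delta)=(\lfloor\lambda_j(y)\rfloor)$ is constant. Put $H_\Delta=H_{b(\Delta)}$. For rational $y\in\Delta$, the complex $\cK_{b(\Delta)}(y)$ is an eigenspace of the logarithmic de Rham complex of $X_N$. So its Hodge spectral sequence degenerates and gives the Hodge filtration of $H(y)$ \cite{EV}. These $y$ are Zariski dense, and the $E_1$ terms over $\Q[\A]$ are free. Hence the spectral sequence degenerates over $\Q[\A]$, and $H_\Delta$ has a basis adapted to the filtration. Choose such bases compatibly with shifts, and let $h_\Delta$ be the endomorphism that multiplies the basis vectors of Hodge degree $j$ by $j$.

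The matrices that change one chamber basis into another have products of wall forms as denominators. Over a number field $K$, the algebra $\fg_{C_0}$ splits into absolutely simple factors $\fs$, which are permuted by $\Lambda$. Let $\pr_\fs$ be the projection of $\End H(y)$ onto $\fs(y)$ that is orthogonal for the trace form. Its poles also lie on walls, since any other polar divisor would have infinitely many polar translates. We spread all of these data out over $\Z[1/S]$ and $\mathcal O_K[1/S]$. Fix $s_0$ such that $s_0\Lambda$ preserves each simple factor, and such that the $s_0$th power of any automorphism of an ideal of $\fg_{C_0}$ is inner.

Let $C\subseteq C_0$ be a coset of height $T$ that meets $U_0$. Then $C\cap U_0$ has a point of order $M(C)\le T^{O(1)}$. To find one, add to a point of order $T^{O(1)}$ an element $Lz$ with $z\in\frac1l\Z^e$, for a sufficiently large prime $l\le T^{O(1)}$; each $v\in\mathcal V$ excludes at most a proportion $1/l$ of the choices. We lift this point to $y_0\in\A$ of size $O(1)$ and take $\A_C$ through $y_0$. Let $\Delta_0$ be the chamber containing $y_0$.

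We call $(C,p)$ \emph{admissible} if $\fg_C$ is an ideal of $\fg_{C_0}$ and $p$ is a prime with $p\equiv1\pmod{M(C)}$ and $p\ge T^{c_0}$. Here $c_0$ is a constant so large that $p>m+2$, that $p\nmid Ss_0$, and that a wall form that is nonconstant on $\A_C$ stays so modulo $p$. For the rest of the section we fix an admissible pair, and we let $\fo$ be the ring of integers of a completion of $K$ above $p$. Put
\[\psi(y)=y_0+p(y-y_0).\]
This map lifts multiplication by $p$. Let $\cY$ be the set of rational points of $\A_C$ that lie off the walls and have denominators prime to $p$. It is stable under $\psi$ and $\Lambda_C$, and it is dense in $\A_C(\mathbb R)\times\A_C(\Z_p)$.

\begin{prop}\label{prop_boy}
For $y\in\cY$ let $\Phi(y)\colon H(y)\otimes\Q_p\to H(\psi y)\otimes\Q_p$ be the crystalline Frobenius. It carries the shift by $u$ to the shift by $pu$. If $\psi(\Delta\cap\A_C)$ meets $\Delta'$, then in the bases of $H_\Delta$ and $H_{\Delta'}$ we have, for all $y\in\cY$,
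\[\Phi(y)=\Phi_1(y)\,p^{h_\Delta},\qquad\Phi_1(y)\in\GL_r(\Z_p).\]
On each residue disc $z=z_1+pw$, the entries of $\Phi_1$ are restricted power series in $\Z_p\langle w\rangle$.
\end{prop}

\begin{proof}
Work over $R=\Z_p\langle w\rangle$. Modulo $p$ the vector $y$ is congruent to an integer vector. So $(\mathcal O(\sum b_jE_j),\nabla_y)$ is quasi-nilpotent, and it defines a logarithmic crystal over $R$ whose cohomology is that of $\cK_b(y)$ \cite[\S6]{Ka}. A local logarithmic lift $F$ of the Frobenius of $\overline X$ satisfies $F^*f_i=f_i^pg_i$ with $g_i\equiv1\pmod p$. Multiplication by $g^y=\exp(\sum y_i\log g_i)$ identifies the pullback of the crystal with the crystal for $(pb,py)$. This is compatible with the Taylor isomorphism $(F_1^*f/F_2^*f)^y$ between two lifts. We obtain an $R$-linear map
\[\mathbb H^m(\cK_b(y))\to\mathbb H^m(\cK_{pb}(py)),\]
compatible with shifts and with changes of $b$. As $p>m$, it is divisible by $p^j$ on the $j$th step of the filtration, because $F^*$ is divisible by $p^j$ on $j$-forms (cf.\ \cite[\S8]{BO}).

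Take $b=b(\Delta)$ and shift by $(p-1)y_0$. Since $p\lfloor\theta\rfloor\le\lfloor p\theta\rfloor$ for real $\theta$, the target maps to $H_{\Delta'}$ at $\psi y$. For $y\in\cY$ the resulting map is given locally by $f^y\omega\mapsto f^{py}g^yF^*\omega$, so it is the Frobenius of $X_N$.

It remains to see that $\det\Phi_1(y)$ is a unit. By density we may assume that $y\in\Delta$ and $\psi y\in\Delta'$. The orbit $y,\psi y,\dots$ is periodic modulo $\Lambda_C$. Over one period, the sum of the spaces $H(\psi^iy)$ is a direct summand of the weakly admissible filtered Frobenius module $H^m(X_N)$. So its Newton and Hodge degrees are equal. Use at each point the basis of its own chamber. The equality then says that the valuations of the determinants of the matrices $\Phi_1$ add up to zero. Each is nonnegative, so each is zero.
\end{proof}

Let $\pr$ be the orthogonal projection onto $\fg_C(y)$. It is the sum of some of the $\pr_\fs$. On the normalizer of $\fg_C(y)$ it is the homomorphism that records the adjoint action.

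\begin{lemma}\label{lem_pHodge}
Let $x\in C\cap U_0$ have order prime to $p$. For the points $y\in\cY$ lying over conjugates $\sigma x$ with $\sigma\equiv1\pmod{M(C)}$, there are Lie subalgebras $\fh(y)\subseteq\End H(y)\otimes\Qb_p$ with the following properties.
\begin{enumerate}
\item The triple $(\fh(y),\fg_C(y),\fc(y))$ acting on $H(y)\otimes\Qb_p$ is isomorphic to the triple $(\fh_{x,p},\fg_C(x),\fc(x))$ acting on $V_{x,p}$. The map $\Phi(y)$ carries it to the triple at $\psi y$.
\item The Hodge filtration of $H(y)$ is split by an element of $\fh(y)$.
\item There are filtered isomorphisms $\fc(y)\cong\fc(y_0)$ carrying $\Ad\Phi(y)$ to $\Ad\Phi(y_0)$.
\item The algebra $\fh'(y)=\pr\fh(y)$ satisfies $\sum_jj\dim\gr^j\fh'(y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be prime to $p$ and kill both $x$ and $y_0$. A toroidal resolution of the normalization of $\overline X$ in $X_N$ is a normal crossings compactification over $\Z_p$. So $H^m(X_N)$ is crystalline, and the comparison isomorphisms are compatible with products and with restriction to open subsets \cite{Be, Fa, Ya}.

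Each embedding $\tau\colon\Qb\to\Qb_p$ gives a filtered fibre functor $D_{{\rm dR},\tau}$ on the tensor category generated by $V_{x,p}$. It takes $V_{x,p}$ to $H(y)\otimes\Qb_p$, for $y$ over the conjugate of $x$ determined by $\tau|_{\Q(\mu_N)}$. When $y\in\A_C$ it takes $I_a(x)$ to $I_a(y)$. Let $\fh(y)$ be the image of the subrepresentation $\fh_{x,p}\subseteq\End V_{x,p}$.

Then (1) holds because fibre functors over $\Qb_p$ are isomorphic and subrepresentations give Frobenius stable subspaces. Part (2) holds because filtered fibre functors split in characteristic zero \cite[IV.2]{Sa}. Part (3) follows from Proposition \ref{prop_struct}(1), since $p$ splits in $\Q(\mu_{M(C)})$.

For (4), let $\fh'_x$ be the projection of $\fh_{x,p}$ to $\fg_C(x)$. Its determinant is a de Rham character of weight $0$, so it comes from an algebraic Hecke character. Hence its Hodge--Tate weights at $\tau$ and at the complex conjugate embedding add up to $0$. Complex conjugation carries $\fh'_x$ to the corresponding algebra $\fh'_{-x}$ for the coset $-C$. The duality $V_{-x,p}\cong V_{x,p}^\vee(-m)$ identifies $\fh'_{-x}$ with $\fh'_x$ as a Galois module. So the two weights are equal, and both vanish.
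\end{proof}

Put $\gamma_\Delta(y)=\pr h_\Delta(y)$. For $y\in\cY\cap\Delta$, this element splits the Hodge filtration $F$ on $\fg_C(y)$. Indeed, $h_\Delta$ differs from a splitting $h\in\fh(y)$ by an element of $F^1\End H(y)$. So $\gamma_\Delta\in\pr h+F^1\fg_C$, and it is conjugate to $\pr h$ under $\exp F^1\fg_C$. By Zariski density, $\ad\gamma_\Delta(y)$ is semisimple for every $y\in\cY$, and its eigenvalues on each simple factor are integers in $[-m,m]$ that do not depend on $y$.

The next lemma shows that the Hodge filtration sees every simple factor.

\begin{lemma}\label{lem_nontriv}
The permutation $\varpi$ of the simple factors of $\fg_C$ induced by $\Phi(y)$ is independent of $y\in\cY$. For each factor $\fs$ there exist $0\le j<s_0$ and a chamber $\Delta$ meeting $\A_C$ such that $\gamma_\Delta$ has a nonzero component in $\varpi^j\fs$.
\end{lemma}

\begin{proof}
Consider the trace of $\pr_{\fs'}\circ\Ad\Phi\circ\pr_\fs\circ\Ad\Phi^{-1}$. On a residue disc it is a quotient of power series, and on $\cY$ it takes only the values $0$ and $\dim\fs$. So it is constant on the disc. The shifts in $s_0\Lambda_C$ permute the discs transitively, which proves the first assertion.

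Let $\fb$ be the sum of the factors for which the second assertion fails, and suppose that $\fb\ne0$. As $\varpi^{s_0}=1$ and $\varpi$ carries the shift by $u$ to the shift by $pu$, the ideal $\fb$ is stable under $\varpi$ and $\Lambda_C$. Let $\cA_\Delta(y)$ be the lattice of elements of $\fb(y)$ whose matrix in the basis of $H_\Delta$ has entries in $\fo$.

Suppose that $y\in\cY\cap\Delta$ and $\psi y\in\Delta'$. Since $\fb(y)\subseteq F^0\End H(y)$, Proposition \ref{prop_boy} shows that $\Ad\Phi(y)$ maps $\cA_\Delta(y)$ into $\cA_{\Delta'}(\psi y)$. The composite of these maps over one period is an automorphism of a semisimple Lie algebra, so it has determinant $\pm1$. Hence each map is onto. Letting such points $y$ tend $p$-adically to $y_0$, we get
\[\Ad\Phi(y_0)\,\cA_\Delta(y_0)=\cA_{\Delta'}(y_0)\]
whenever $\psi(\Delta\cap\A_C)$ meets $\Delta'$. Any two chambers meeting $\A_C$ both meet $\psi^s(\Delta_0\cap\A_C)$ for large $s$. So $\cA_\Delta(y_0)$ is independent of $\Delta$. By shifting, the same holds at every point of $y_0+\Lambda_C$, and these points are dense in $\A_C(\Z_p)$.

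Let $\cA$ be the module of sections of $\fb$ over $\A_C$ whose matrix in the basis of $H_{\Delta_0}$ has entries in $K[z]$. In the basis of another chamber meeting $\A_C$, such a section is bounded on a dense subset of $\A_C(\Z_p)$. Its poles lie on walls, and each wall that meets $\A_C$ has $\Z_p$-points in $\A_C$. So it has no poles. Thus $\cA$ is stable under $\Lambda_C$.

There is also a stable lattice at infinity. Let $R_\infty$ be the ring of rational functions of degree at most $0$ in $z$, and let $z_1$ denote the first coordinate. Consider the complex $\cK_b$ over $R_\infty$ with differential $z_1^{-1}\nabla_y$. The image $\mathcal E$ of its $m$th cohomology in $\cD_C$ is an $R_\infty$-lattice. A shift changes only those $b_j$ for which $\lambda_j$ is nonconstant on $\A_C$. For these, every $(\lambda_j(y)-k)/z_1$ is a unit of $R_\infty$. Hence $\mathcal E$ is stable under $\Lambda_C$.

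Now $\cA\cap z_1^k\End\mathcal E$ is a finite dimensional $K$-space that is stable under $\Lambda_C$, and for large $k$ it spans $\fb$. So $\fb$ is a quotient of a difference module with constant coefficients, and its Galois group is commutative. This is impossible, because that group contains all inner automorphisms of $\fb$.
\end{proof}

\section{General Position and Equidistribution}\label{sec_lemmas}

We first work over an algebraically closed field of characteristic zero. A \emph{grading} of a semisimple subalgebra $\fb\subseteq\mathfrak{gl}_r$ is an element $\gamma\in\fb$ such that $\ad\gamma$ is semisimple with integer eigenvalues in $[-m,m]$. It defines a decreasing filtration $F$ of $\fb$, and its \emph{type} is $\nu=\dim\fb/F^0$. The adjoint orbit of $\gamma$ has dimension $2\nu$, and it fibres over the $\nu$-dimensional orbit of $F$.

Let $\gamma_1,\dots,\gamma_\kappa$ be gradings of type $\nu$ of a common $\fb$, with filtrations $F_i$. We call the tuple \emph{degenerate} if one of the following holds.
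\begin{itemize}
\item[(a)] There is a subalgebra $\fh'\subseteq\fb$ such that, for every $i$, the filtration $F_i$ is split by an element of $\fh'$ and $\fh'+F_i^0\neq\fb$.
\item[(b)] There is a simple factor $\fs$ of $\fb$ on which every $F_i$ is nontrivial, and
\[F_i^j\fs=q\bigl(\fh''\cap\theta^i(F^j\End\fc)\theta^{-i}\bigr)\qquad\text{for all }i,j.\]
Here $\fc$ is some vector space of dimension at most $r^2$, with a filtration $F$ whose jumps lie in $[-m,m]$. Also $\theta\in\GL(\fc)$, and $q$ is a linear map from a subspace $\fh''\subseteq\End\fc$ to $\fs$.
\end{itemize}

\begin{lemma}\label{lem_position}
There is $\kappa=\kappa(r,m)$ such that, for each $\nu\geq1$, the Zariski closure of the degenerate tuples of type $\nu$ in $\mathfrak{gl}_r^\kappa$ has dimension less than $2\nu\kappa$.
\end{lemma}

\begin{proof}
The auxiliary data $\fb,\fh',F,\theta,\fh'',q$ vary in a constructible family whose dimension $c$ is independent of $\kappa$. It suffices to show that, once these data are fixed, each $F_i$ is confined to a set of dimension less than $\nu$. The total dimension is then at most $c+(2\nu-1)\kappa$.

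In case (b) this is clear, as the component of $F_i$ in $\fs$ is determined. In case (a), let $\mathcal C$ be one of the finitely many orbits of gradings, and let $\gamma\in\fh'\cap\mathcal C$. As $\ad\gamma$ is semisimple, the tangent space of $\fh'\cap\mathcal C$ at $\gamma$ lies in $\fh'\cap[\fb,\gamma]=[\fh',\gamma]$. The tangent space to the orbit of the filtration is $\fb/F^0$, and the image of $[\fh',\gamma]$ in it is $(\fh'+F^0)/F^0$. This is a proper subspace by hypothesis.
\end{proof}

Fix such a $\kappa$. The closures in the lemma are defined over $\Q$ and are invariant under simultaneous conjugation. Fix $D$ such that they are cut out by equations of degree at most $D$. Let $\mathcal P_\nu$ be a basis, with integer coefficients, of the space of these equations.

\begin{lemma}\label{lem_equi}
There is $c(e)$ with the following property. Let $M\ge1$, $0<\eta<1$ and $R\ge(2M/\eta)^{c(e)}$. Suppose that $z\in(\Q/\Z)^e$, and that $\langle v,z\rangle$ has order greater than $R$ whenever $v\in\Z^e$ and $0<|v|\le R$. Then every cube of side $\eta$ in $(\mathbb R/\Z)^e$ contains a point $\sigma z$ with $\sigma\in\widehat\Z^*$ and $\sigma\equiv1\pmod M$.
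\end{lemma}

\begin{proof}
The trace of a root of unity $\zeta$ from $\Q(\zeta,\mu_M)$ to $\Q(\mu_M)$ has absolute value at most $1$. So for $0<|v|\le R$ the mean of $\exp(2\pi i\sigma\langle v,z\rangle)$ over $\sigma$ is $O(MR^{-1/2})$. By the Erd\H{o}s--Tur\'an--Koksma inequality, the discrepancy is $O_e(R^{-1}+MR^{-1/2}\log^eR)$. This is less than $\eta^e$ if $c(e)$ is large.
\end{proof}

\begin{lemma}\label{lem_schwarz}
Let $g\in\fo\langle w_1,\dots,w_e\rangle$, and suppose that $\ord_pg(0)<p^{k-1}$. Then there is a residue class of $\Z_p^e$ modulo $p^k$ on which $g$ has no zero.
\end{lemma}

\begin{proof}
In multi-index notation, the Mahler expansion is $g=\sum_ia_i\binom wi$ with $a_i\in i!\,\fo$. Modulo $(p^k)!$ only the indices $i\in[0,p^k)^e$ contribute. Suppose that $g$ has a zero $w^{(j)}\equiv j\pmod{p^k}$ for each $j\in[0,p^k)^e$. By Lucas's theorem the matrix $\binom{w^{(j)}}{i}$ is unitriangular modulo $p$. Hence $g(0)=a_0$ is divisible by $(p^k)!$, contrary to hypothesis.
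\end{proof}

\section{Proofs}\label{sec_proofs}

We keep the notation of Section \ref{sec_hodge}. The essential point of the next proposition is that its exponent does not depend on $C$ or $p$.

\begin{prop}\label{prop_key}
There is a constant $c$, depending only on $X$, the $f_i$ and $C_0$, with the following property. If $(C,p)$ is admissible, and $x\in C\cap U_0$ has order prime to $p$ and is $p^c$-generic in $C$, then $\fh_{x,p}\supseteq\fg_C(x)$.
\end{prop}

\begin{proof}
We may assume that $\fg_C\ne0$. Write all matrices in the basis of $H_{\Delta_0}$. We use the coordinate $z$, in which $y_0$ is the origin, $\Lambda_C=\Z^e$, and $\psi$ is multiplication by $p$. Call a $p$-adic vector \emph{bounded} if its coordinates have valuation at least $-p^{O(1)}$. Call a number \emph{large} if its valuation is at most $p^{O(1)}$. A nonzero element of $K$ of logarithmic height $p^{O(1)}$ has both properties. By Proposition \ref{prop_boy}, the operator $\beta=\Ad\Phi(y_0)^{-1}$ and its inverse are bounded.

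\medskip\noindent\emph{Step 1: translates of one filtration.}
Fix a simple factor $\fs$ of $\fg_C$, and take $j$ and $\Delta$ from Lemma \ref{lem_nontriv}. After translation by $s_0\Z^e$, the polytope $\Delta\cap\A_C$ is defined by $O(1)$ inequalities with integer coefficients of size $p^{O(1)}$. So it contains a cube $\cQ_\Delta$ of side $\eta=p^{-O(1)}$. We use the same $\eta$ for all factors.

Put $\xi(\gamma)=(1,\gamma,\dots,\gamma^{\otimes D})$, and put $\xi_u=\xi(\gamma_{\Delta+u})$ for $u\in s_0\Z^e$. If $|u|\le p^{O(1)}$, the change of basis to $H_{\Delta+u}$ is a product of $p^{O(1)}$ translates of finitely many fixed matrices. Hence $\xi_u$ has degree $p^{O(1)}$ in $z$, and $\xi_u(y_0)$ has logarithmic height $p^{O(1)}$.

The $\xi_u$ span a difference module for the shifts by $s_0\Z^e$. Its fibre $\cW$ at $y_0$ is therefore stable under the inner automorphisms of $\fg_C(y_0)$. In particular $\cW$ is stable under $\beta^{s_0}$, and it contains $\xi(\gamma)$ for every $\gamma$ in the adjoint orbit $\mathcal C$ of $\gamma_\Delta(y_0)$.

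The module has rank $O(1)$, so it is already spanned by the $\xi_u$ with $|u|\le O(1)$. A nonzero maximal minor of these vectors has degree $p^{O(1)}$, so it cannot vanish at all points of $s_0\Z^e$ in a sufficiently large cube of side $p^{O(1)}$. By shift invariance we obtain $R_1=p^{O(1)}$ such that
\begin{equation}\label{for_span}
\text{the $\xi_u(y_0)$, for $u$ in any cube of side $R_1$, span $\cW$.}
\end{equation}
If the cube lies within $p^{O(1)}$ of the origin, Cramer's rule writes each bounded vector of $\cW$ as a combination of these vectors with bounded coefficients.

Let $\nu$ be the type of $\gamma_\Delta$. Regard each $P\in\mathcal P_\nu$ as a multilinear form in $\xi(\gamma_1),\dots,\xi(\gamma_\kappa)$. By Lemma \ref{lem_position}, some $P$ is nonzero on $\mathcal C^\kappa$, and hence on $\cW^\kappa$. So it takes a nonzero, and therefore large, value at vectors $\omega_1,\dots,\omega_\kappa$ chosen from \eqref{for_span}. The span of $\mathcal P_\nu$ is invariant under conjugation, and $\beta^{\pm j}$ is bounded. So after changing $P$ we may assume that
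\begin{equation}\label{for_large}
P(\beta^j\omega_1,\dots,\beta^j\omega_\kappa)\text{ is large.}
\end{equation}

\medskip\noindent\emph{Step 2: choice of digits.}
Number the simple factors $\fs_0,\fs_1,\dots$, and write $j_a,\Delta_a',P_a$ for the data that Step 1 attaches to $\fs_a$. Let $s=O(1)$ be a multiple of $2s_0$ with $p^{s/2}\eta\ge R_1+2$. To $\fs_a$ we assign the \emph{times}
\[n_{a,i}=j_a+(a\kappa+i)s,\qquad1\le i\le\kappa.\]
There are $O(1)$ times, each of size $O(1)$, and consecutive times differ by at least $s/2$.

Going through the times in increasing order, we choose chambers $\Delta_{a,i}=\Delta'_a+u$ and a nested sequence of cubes, beginning with the unit cube. At time $n=n_{a,i}$, the current cube dilated by $p^n$ has side at least $R_1+2$. So it contains $\cQ_{\Delta_a'}+u$ for all $u$ in some cube of side $R_1$. Apply \eqref{for_span} for this cube to the bounded vector $\beta^{j_a-n}\omega_i\in\cW$. By multilinearity, for one of these $u$ the value \eqref{for_large} stays large when its $i$th argument is replaced by $\beta^n\xi_u(y_0)$. Make this replacement, and take $p^{-n}(\cQ_{\Delta'_a}+u)$ as the next cube.

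We end with a cube $\cQ$ of side $p^{-O(1)}$ such that $\psi^{n_{a,i}}\cQ\subseteq\Delta_{a,i}$ for all $a$ and $i$. For $n=n_{a,i}$ put
\[\Gamma_{a,i}(y)=\Ad\bigl(\Phi(\psi^{n-1}y)\cdots\Phi(y)\bigr)^{-1}\gamma_{\Delta_{a,i}}(\psi^ny),\]
and let
\[\Psi(y)=\prod_aP_a\bigl(\Gamma_{a,1}(y),\dots,\Gamma_{a,\kappa}(y)\bigr).\]
By construction $\Psi(y_0)$ is large.

\medskip\noindent\emph{Step 3: choice of a conjugate.}
On the disc $z=pw$, Proposition \ref{prop_boy} gives $\Psi=g/g'$ with $g,g'\in\fo\langle w\rangle$. Here $g'$ is a product of $p^{O(1)}$ factors, each of which is $p$, or a wall form or $\det\Phi_1$ evaluated at some $\psi^ny$. So $g'$ does not vanish on $\cY$, and $g(0)$ is large. By Lemma \ref{lem_schwarz} there are $k=O(1)$ and $z^*\in p\Z^e$ such that $\Psi\ne0$ at all points of $\cY$ with $z\equiv z^*\pmod{p^k}$.

Let $z_x\in(\Q/\Z)^e$ be the coordinate of $x$. Suppose that $\langle v,z_x\rangle$ has order at most $R$ for some $v$ with $0<|v|\le R$. Then Cramer's rule gives a linear form of size $R^2p^{O(1)}$ that kills $x$ and is nonconstant on $C$. So for large $c$, Lemma \ref{lem_equi} applies to $z_x$, with $M=M(C)$ and the cube $p^{-k}(\cQ-z^*)$. It gives a lift $z'$ of a conjugate of $z_x$ in that cube.

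The point $y$ with coordinate $z^*+p^kz'$ lies in $\cQ$. Since $p\equiv1\pmod{M(C)}$ and $p$ is prime to the order of $x$, this point lies over a conjugate $\sigma x$ with $\sigma\equiv1\pmod{M(C)}$. Moreover $\Psi(y)\neq0$.

\medskip\noindent\emph{Step 4: conclusion.}
Fix $a$, and write $\fs=\fs_a$. Since $\psi^{n_{a,i}}y\in\Delta_{a,i}$, the grading $\Gamma_{a,i}(y)$ defines the filtration $F_i$ obtained by transporting the Hodge filtration at $\psi^{n_{a,i}}y$ back to $y$. By Lemma \ref{lem_pHodge}, $F_i$ is split by an element of $\fh(y)$. By the choice of $j_a$, it is nontrivial on $\fs$. The tuple $(\Gamma_{a,i}(y))_i$ is not degenerate, because $P_a$ does not vanish on it.

As (a) fails, we have $\fh'(y)+F_i^0=\fg_C(y)$ for some $i$. Grade $\fg_C(y)$ by an element of $\fh'(y)$ that splits $F_i$. Then $\fh'(y)$ contains all pieces of negative degree. Pieces of opposite degrees have equal dimensions, so Lemma \ref{lem_pHodge}(4) forces $\fh'(y)$ to contain all pieces of positive degree as well. These pieces generate an ideal containing $\fs$. Thus $\fh'(y)\supseteq\fs$.

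Let $\fn$ be the kernel of the action of $\fh(y)$ on $\fc(y)$. Then $\pr_\fs\fn$ is an ideal of $\fs$. Suppose that it is zero. Then $\pr_\fs$ factors through the image $\fh''$ of $\fh(y)$ in $\End\fc(y)$, compatibly with the gradings. By Lemma \ref{lem_pHodge}(3), the filtrations $F_i$ on $\fc(y)$ are the translates of one filtration by the powers of $\theta=\beta^s$. This is condition (b), which fails. So $\pr_\fs\fn=\fs$.

By Proposition \ref{prop_struct}(2), $[\fn,\fn]$ lies in $\fg_C(y)$. It projects onto $\fs$ and is normalized by $\fh'(y)\supseteq\fs$, so it contains $\fs$. Thus $\fh(y)$ contains every simple factor of $\fg_C(y)$, and Lemma \ref{lem_pHodge}(1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}\textup{(1)} and \textup{(2)}]
For a coset $C$ meeting $U$, let $\rho(C)$ and $\delta(C)$ be the maxima of $\rho$ and $\delta$ on $C\cap U$. We will show that every such coset $C_0$ has a nonempty open subset on which both maxima are attained. This implies (1). Indeed, the closure of $\{\rho\le k\}$ is a finite union of cosets $C_0$ in each of which this set is dense, and then $\rho(C_0)\le k$. The same applies to $\delta$. We may assume that $\dim C_0>0$.

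Consider only cosets $C\subseteq C_0$ that meet $U_0$. Call $C$ \emph{typical} if $\fg_C$ is an ideal of $\fg_{C_0}$, $\rho(C)=\rho(C_0)$ and $\delta(C)=\delta(C_0)$. Thus $C_0$ is typical. We claim the following.
\begin{equation}\label{for_claim}
\parbox{0.82\textwidth}{If $C\subseteq C'$, the coset $C'$ is typical, and $\fh_{x,p}\supseteq\fg_{C'}(x)$ for some $x\in C\cap U_0$ and some $p$, then $C$ is typical.}
\end{equation}
First, $\fg_C(x)$ is normalized by $\fh_{x,p}$. So it is an ideal of $\fg_{C'}(x)$, and hence of $\fg_{C_0}(x)$. Next, Proposition \ref{prop_struct}(3) at $p$, together with the independence of $\rho$ from $\ell$, gives
\[\rho(C')\le\rk\fg_{C'}+\rk\fk_p(C')=\rho(x).\]
Finally, let $x'\in C'\cap U$ and let $\ell$ be arbitrary. A simple factor of $\fh^{\rm ss}_{x',\ell}$ either is a factor of $\fk_\ell(C')$, and so of $\fh_{x,\ell}^{\rm ss}$, or embeds in a simple factor of $\fg_{C'}$, and so of $\fh_{x,p}^{\rm ss}$. Hence $\delta(C')=\delta(x)$, which proves \eqref{for_claim}.

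Let $C$ be a maximal atypical coset, and suppose that its height $T$ is large. Translating the base point of $C$ by points of $2$-power order gives a dense subset of $C$. So we can choose $x\in C\cap U_0$ that is $T$-generic in $C$ and whose order has $O(\log T)$ distinct prime factors. We construct cosets
\[C_0\supsetneq C_1\supsetneq\dots\supsetneq C_{d+1}\supseteq C\]
of height $(\log T)^{O(1)}$, which is absurd.

Suppose that $C_i$ has been constructed. As $T$ is large, $C_i\ne C$, so $C_i$ is typical. By the quantitative form of Linnik's theorem \cite[Ch.~18]{IK}, there are $\gg Y/(M^2\log Y)$ primes $p\le Y$ with $p\equiv1\pmod M$, once $Y$ exceeds a fixed power of $2M$. Hence there is a prime $p\le(\log T)^{O(1)}$, not dividing the order of $x$, such that $(C_i,p)$ is admissible.

By Proposition \ref{prop_key} and \eqref{for_claim}, $x$ is not $p^c$-generic in $C_i$. So $\langle v,x\rangle=0$ for some $v$ that is nonconstant on $C_i$ and satisfies $|v|\le p^c\le T$. As $x$ is $T$-generic in $C$, the form $v$ vanishes on $C$. We take $C_{i+1}$ to be the component of $C_i\cap\ker v$ that contains $C$.

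This contradiction shows that the maximal atypical cosets have bounded height. So there are finitely many, and they are proper subsets of $C_0$. Every point of $U_0$ outside them is itself a typical coset, and so it attains both maxima. This proves (1).

For (2), take $C=C_0$ and any admissible $p$. The points of order prime to $p$ are dense in $C_0$, so some point of $U_0$ satisfies the hypotheses of Proposition \ref{prop_key}. Now apply Proposition \ref{prop_struct}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}\textup{(3)}]
An eigenform occurring at $x$ determines a simple quotient of $\fh_{x,\ell}$. If two eigenforms determine the same quotient of the Lie algebra of some Galois representation, then they are twists. Indeed, the identity component of their joint projective image is the graph of an inner automorphism of $\mathrm{PGL}_2$ or $\mathrm{PGSp}_4$. This graph is its own normalizer, so the two projective representations are conjugate. In particular, only finitely many twist classes occur at each $x$.

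Suppose that eigenforms $g_1,g_2,\dots$, no two of which are twists, occur at points $x_1,x_2,\dots$. Let $C$ be a minimal closed set containing infinitely many of the $x_i$. It is a coset of positive dimension. After passing to a subsequence, all $x_i$ lie in $C$, and each proper closed subset of $C$ contains only finitely many of them.

Now apply our results to $X\times X$, with its $2d$ units, and the coset $C\times C$. Its representations are $V_{x,\ell}\otimes V_{x',\ell}$, and they have the same semisimple Galois Lie algebras as $V_{x,\ell}\oplus V_{x',\ell}$. By restriction to the subcosets $C\times\{x'\}$ and $\{x\}\times C$, we see that $\fg_{C\times C}=\fg_C\oplus\fg_C$. So Proposition \ref{prop_key} supplies a prime $p$ with
\begin{equation}\label{for_pair}
\rho(C\times C)\ge2\rk\fg_C+\rk\fk_p(C).
\end{equation}
Discard the finitely many $g_i$ that correspond to factors of $\fk_p(C)$.

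Let $M$ be the order of a point of $C$, and let $\sigma,\sigma'\in\widehat\Z^*$ be congruent to $1$ modulo $M$. The representation attached to $g_i$ is a representation of $\mathrm{Gal}(\Qb/\Q)$, so $g_i$ occurs at both $\sigma x_i$ and $\sigma'x_i$. The Galois Lie algebras at these two points therefore share the factors of $\fk_p(C)$ and at least one further simple factor. By Proposition \ref{prop_struct}(3),
\[\rho(\sigma x_i,\sigma'x_i)\le2\rk\fg_C+\rk\fk_p(C)-1.\]

These pairs are dense in $C\times C$. To see this, consider an equation $\langle v,x\rangle+\langle v',x'\rangle=0$ in which $v$, say, is nonconstant on $C$. The order of $\langle v,x_i\rangle$ tends to infinity, so the proportion of pairs $(\sigma x_i,\sigma'x_i)$ satisfying the equation tends to zero. Hence finitely many such equations cannot cover all the pairs. Part (1) for $X\times X$ now contradicts \eqref{for_pair}.
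\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_forms} and \ref{thm_families}]
Apply Theorem \ref{thm_main} to $X_t$, and also to $X_1'$ if $t=1$. The exponents are integral linear functions of the parameter, and they are clean by Lemma \ref{lem_hyp}. The Jacobi sums in that lemma are Hecke characters, so they affect neither $\rho$, nor $\delta$, nor the set of eigenforms that occur.
\end{proof}

\section{Closing Remarks}\label{sec_remarks}

Theorem \ref{thm_main} applies equally to the clean sums of Appell--Lauricella and Selberg type. Applied to a product of two varieties, it also governs transformations between two different sums, since a common simple factor lowers the rank of the pair.

If $t$ is algebraic, we may use the Weil restriction of the variety to $\Q$, together with the norms of the units. The resulting representation is the tensor product of the conjugates of the original one. So Theorem \ref{thm_forms}, and the statements on $\delta$ and on closed forms in Theorem \ref{thm_families}, hold for every algebraic $t\neq0$.

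We have not made the constants explicit, so the proof does not yet produce the complete list of families for a given $n$ and $t$. Our bounds also depend on $t$. It would be interesting to know whether, for each $n$, only finitely many rational arguments admit an evaluation that is not valid for all $t$.

\end{document}
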